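\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf Self-similar blow-up for $H^{1}$-supercritical focusing Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract }
We study the focusing Schr\"odinger equation
$$
iu_t+\Delta u+|u|^{p-1}u=0\quad\mbox{in }\R^N,
$$
where $N\geq3$ and $p>\frac{N+2}{N-2}$. If $p$ is below the Joseph--Lundgren exponent, which is no restriction for $N\leq10$, we prove that there are infinitely many smooth radial self-similar blow-up profiles with non-oscillating slow decay $O(|x|^{-\frac2{p-1}})$. For every $N\geq 3$ and every $p>\frac{N+2}{N-2}$, we then construct solutions of finite mass and energy which blow up at the self-similar rate. Their blow-up set can be a single point, or any given compact subset of a subspace of suitable codimension. The profiles are obtained by perturbing the slowly decaying solution of the Lane--Emden equation.

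{\small{\bf Keywords}\quad Nonlinear Schr\"odinger equations; $H^1$-supercritical; Self-similar blow-up; Slow decay}

{\small{\bf MSC}\quad 35Q55; 35B44; 35C06}

\section{Introduction}

The focusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^{p-1}u=0,\quad x\in\R^N,
\end{equation}
is the basic model of wave collapse in optics and plasma physics (see \cite{SS}). We set
$$
m=\frac2{p-1},\qquad s_c=\frac N2-m .
$$
For $s_c\geq0$ the virial argument \cite{Gl} shows that solutions can blow up, but it does not describe the singularity. The simplest candidates are the self-similar solutions
$$
u(t,x)=|t|^{-\frac m2-i\omega}Q\big(x/\sqrt{|t|}\big),\qquad t<0,\quad \omega\in\R .
$$
Such a function solves (\ref{NLS}) exactly when
\begin{equation}\label{profile}
\Delta Q-\omega Q+\frac i2\big(mQ+\xi\cdot\nabla Q\big)+|Q|^{p-1}Q=0,\quad \xi\in\R^N .
\end{equation}

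A radial solution of (\ref{profile}) generally contains a tail oscillating like $e^{-i|\xi|^2/4}$. The corresponding $u$ then loses regularity away from the origin as $t\to0$. The relevant profiles are those without this tail. Write $Q(\xi)=q(s)$ with $s=|\xi|^2/4$. We call $(Q,\omega)$ an {\em admissible profile} if $Q$ is a smooth, radial, nowhere vanishing solution of (\ref{profile}) and
\begin{equation}\label{adm}
\frac{sq'}{q}+\frac m2+i\omega\ \mbox{ is holomorphic and $O(|s|^{-1})$ in some half-plane }\re s>S .
\end{equation}
By Cauchy's estimates, (\ref{adm}) implies the customary conditions
$$
Q(\xi)=c\,|\xi|^{-m-2i\omega}\big(1+O(|\xi|^{-2})\big)\ \mbox{ with }c\neq0,\qquad |\partial^\alpha Q|\leq C_\alpha\langle\xi\rangle^{-m-|\alpha|}.
$$

Non-oscillating profiles are known in the slightly mass-supercritical regime $0<s_c\ll1$, by the work of Kopell and Landman \cite{KL}, Rottsch\"afer and Kaper \cite{RK}, and Bahri, Martel and Rapha\"el \cite{BMR}. See also \cite{MRS1} for the dynamics in that regime. With computer assistance, Donninger and Sch\"orkhuber \cite{DS} and Dahne and Figueras \cite{DF} found profiles for $N=p=3$, and \cite{DF} also treats one exponent for $N=1$. Exponents close to $3$ in $\R^3$ are covered in \cite{DL}. When $0<s_c<1$, Z. Li \cite{ZL} showed that such profiles generate blow-up in $H^1$.

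Much less is known in the $H^1$-supercritical case $s_c>1$, that is, for $N\geq3$ and $p>p_S(N):=\frac{N+2}{N-2}$. Here a second exponent appears, the Joseph--Lundgren exponent \cite{JL}
$$
p_{JL}(N)=+\infty\ \mbox{ if }N\leq10,\qquad p_{JL}(N)=1+\frac4{N-4-2\sqrt{N-1}}\ \mbox{ if }N\geq11 .
$$
Merle, Rapha\"el and Rodnianski \cite{MRR} constructed type II blow-up for $p>p_{JL}$, and Rapha\"el and Szeftel \cite{RS} constructed log-log blow-up on a sphere for $p=5$. Further constructions were recently given by X. Li \cite{XL1,XL2}. For the defocusing equation, blow-up was obtained in \cite{MRRS}, and at the self-similar rate, for particular dimensions and powers, in \cite{BCGS,OAI}. For the focusing equation with $s_c>1$, Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} record the existence of self-similar blow-up as a completely open problem. We solve this problem here.

Our starting point is the Lane--Emden equation
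\begin{equation}\label{LE}
\Delta w+w^p=0\ \mbox{ in }\R^N,\qquad w(0)=1 .
\end{equation}
For $p>p_S$ its radial solution is positive and decays slowly: as $r\to\infty$,
\begin{equation}\label{slow}
r^mw(r)\to L:=\big(m(N-2-m)\big)^{\frac1{p-1}},\qquad r\,(r^mw)'\to0
\end{equation}
(see \cite{JL} or \cite[Section 9]{QS}). The range $p_S<p<p_{JL}$ is the same as $1<s_c<2+\sqrt{N-1}$, and in this range we put
$$
a=s_c-1>0,\qquad \nu=\tfrac12\sqrt{N-1-(s_c-2)^2}>0 .
$$
Our first theorem provides the profiles.

\begin{theorem}\label{T1}
Let $N\geq3$ and $p_S(N)<p<p_{JL}(N)$. Then (\ref{profile}) has a sequence of admissible profiles $(Q_k,\omega_k)$ with $Q_k(0)=\lambda_k^{-m/2}\to\infty$. As $k\to\infty$,
\begin{itemize}
\item[{\rm (1).}] $\lambda_{k+1}/\lambda_k\to e^{-\pi/\nu}$, and $(-1)^k\lambda_k^{-a/2}\omega_k$ has a finite nonzero limit;
\item[{\rm (2).}] $\lambda_k^{m/2}Q_k(\sqrt{\lambda_k}\,\cdot)\to w$ locally uniformly;
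\item[{\rm (3).}] $|\xi|^m|Q_k(\xi)|\to L$ uniformly outside every neighborhood of the origin.
\end{itemize}
\end{theorem}

\begin{remark}
Theorem \ref{T1} covers all $H^1$-supercritical exponents when $3\leq N\leq10$, and the cubic equation when $5\leq N\leq12$. The frequencies $\omega_k$ tend to zero and take both signs. The theorem is the Schr\"odinger counterpart of results for the heat equation \cite{Tr,BQ,CRS} and for the wave equation \cite{BMW,DD}.
\end{remark}

Self-similar solutions have infinite mass. The next theorem shows that they nevertheless describe the singularities of finite energy solutions, also in higher dimensions than that of the profile. We write $x=(y,z)\in\R^n\times\R^{N-n}$. The {\em blow-up set} of a solution on $[-T,0)$ consists of the points $x_0$ such that $u$ is unbounded in every neighborhood of $(0,x_0)$.

\begin{theorem}\label{T2}
Let $3\leq n\leq N$ and $p>p_S(N)$, and let $(Q,\omega)$ be an admissible profile in dimension $n$. Let $E\subset\R^{N-n}$ be a nonempty compact set (a point if $n=N$), and let $K\geq4N$ be an integer. Then there are $T>0$ and a solution $u\in C([-T,0);H^K(\R^N))$ of (\ref{NLS}), with $|x|u(t)\in L^2$, such that
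\begin{itemize}
\item[{\rm (1).}] $\|u(t)\|_{\infty}\sim|t|^{-\frac1{p-1}}$;
\item[{\rm (2).}] the blow-up set of $u$ is $\{0\}\times E$;
\item[{\rm (3).}] for every $z_0\in E$, locally uniformly in $(\xi,\zeta)\in\R^n\times\R^{N-n}$,
$$
|t|^{\frac m2+i\omega}\,u\big(t,\sqrt{|t|}\,\xi,\ z_0+\sqrt{|t|}\,\zeta\big)\to Q(\xi)\quad\mbox{as }t\to0^- .
$$
\end{itemize}
\end{theorem}

Taking $n=N$ gives point blow-up with each of the radial profiles of Theorem \ref{T1}. Taking $n$ smaller removes the upper bound on $p$.

\begin{theorem}\label{T3}
Let $N\geq3$ and $p>\frac{N+2}{N-2}$, and let $n$ be the smallest integer larger than $\frac{2(p+1)}{p-1}$. Then $3\leq n\leq N$. For every nonempty compact $E\subset\R^{N-n}$, equation (\ref{NLS}) has a solution of finite mass and energy which blows up at the self-similar rate exactly on $\{0\}\times E$, and which is asymptotically self-similar at each blow-up point. In particular, self-similar blow-up at a single point occurs for every $H^1$-supercritical exponent in every dimension.
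\end{theorem}

\begin{remark}
For $N\geq11$ and $p\geq p_{JL}(N)$, the profiles in Theorem \ref{T3} are cylindrical. We do not decide whether radial profiles exist in that range, and we make no claim about stability.
\end{remark}

The proof of Theorem \ref{T1} uses the perturbative approach that Cheng and Wei \cite{CW} applied to quasilinear Schr\"odinger equations, following D\'avila, del Pino, Musso and Wei \cite{DPMW}. A scaling turns the extra terms of the equation into a small perturbation of (\ref{LE}). The slowly decaying solution $w$ serves as a first approximation, and finitely many parameters are then adjusted by degree theory. In our case $\tilde Q=\lambda^{m/2}Q(\sqrt\lambda\,\cdot)$ satisfies
\begin{equation}\label{scaled}
\Delta\tilde Q+|\tilde Q|^{p-1}\tilde Q=\lambda\Big[\omega\tilde Q-\frac i2\big(m\tilde Q+\xi\cdot\nabla\tilde Q\big)\Big].
\end{equation}
As in \cite{BQ,CRS,DD}, the oscillation of $w$ around $Lr^{-m}$ produces infinitely many matchings. Two features are specific to (\ref{profile}). The phase of $Q$ adds a third matching condition, which we meet by varying $\omega$. Also, the forbidden tail is smaller than $|\xi|^{-m}$, so it cannot be excluded by a decay condition on the real axis. We exclude it by working in a complex half-plane, where it grows exponentially.

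For Theorem \ref{T2} we solve backward from the blow-up time, in the spirit of Merle \cite{Me}. The use of a blow-up time that depends on the point through a very flat function comes from the work of Cazenave, Martel and Zhao \cite{CMZ} and of Cazenave, Han and Martel \cite{CHM} on ODE-type blow-up. Cylindrical type I profiles for the heat equation were localized in \cite{MRS2}. To allow all real $p$ we work with nowhere vanishing solutions, as Cazenave and Naumkin \cite{CN} do.

Throughout, $C$ is a positive constant that may change from line to line, and $f\sim g$ means $C^{-1}g\leq f\leq Cg$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and, for holomorphic $\varphi$, $\varphi^*(s)=\overline{\varphi(\bar s)}$.

\section{Proof of Theorem \ref{T1}}

In this section we construct a family of solutions regular at the origin and a family satisfying (\ref{adm}), and we show that they meet infinitely often.

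Put $r=|\xi|$, $s=r^2/4$, $D=s\frac{d}{ds}$ and $Q=Lr^{-m}v(s)$. With $b=L^{p-1}/4$, equation (\ref{profile}) becomes
\begin{equation}\label{veq}
D^2v+aDv+b(|v|^{p-1}-1)v+s(iDv-\omega v)=0 .
\end{equation}
Where $v\neq0$, we set $f=\log|v|$ and $j=\im(Dv/v)$. Then (\ref{veq}) is equivalent to
\begin{equation}\label{fj}
\begin{cases}
D^2f+aDf+b(e^{(p-1)f}-1)=s(j+\omega)-(Df)^2+j^2,\\
Dj+aj=-sDf-2jDf .
\end{cases}
\end{equation}
Let $\kappa=(p-1)b=\frac{N-2-m}2$. In terms of $X=(f,Df,j)\in\R^3$, this system reads
\begin{equation}\label{sys}
DX=(\mathsf M+s\mathsf J)X+\omega s\,e_2+\mathsf N(X),
\end{equation}
where $e_2=(0,1,0)$, the term $\mathsf N(X)=O(|X|^2)$ does not depend on $s$ or $\omega$, and
$$
\mathsf M=\begin{pmatrix}0&1&0\\-\kappa&-a&0\\0&0&-a\end{pmatrix},\qquad
\mathsf J=\begin{pmatrix}0&0&0\\0&0&1\\0&-1&0\end{pmatrix}.
$$
The eigenvalues of $\mathsf M$ are $-a$ and the roots of $\Theta(\sigma)=\sigma^2+a\sigma+\kappa$. Since $4\kappa-a^2=4\nu^2$, these roots are $\sigma_\pm=-\frac a2\pm i\nu$.

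We first consider the linear problem
\begin{equation}\label{lin}
DX=(\mathsf M+s\mathsf J)X+\omega s\,e_2 .
\end{equation}
It has solutions of the form
$$
f=\sum_{k\geq0}f_ks^{\sigma+2k},\qquad j=-\sum_{k\geq0}\frac{\sigma+2k}{\sigma+2k+1+a}\,f_ks^{\sigma+2k+1},
$$
where
\begin{equation}\label{rec}
f_{k+1}=-\frac{(\sigma+2k)\,f_k}{(\sigma+2k+1+a)\,\Theta(\sigma+2k+2)} .
\end{equation}
The choice $\sigma=\sigma_\pm$, $f_0=1$ gives solutions $X_\pm$ for $\omega=0$. The choice $\sigma=1$, $f_0=1/\Theta(1)$ gives a real solution $X_0$ for $\omega=1$. These three functions are holomorphic in $\C\setminus(-\infty,0]$, and $X_-=X_+^*$. As $s\to0$,
$$
X_+=s^{\sigma_+}(e_++O(s)),\qquad X_0=O(s),\qquad\mbox{where }e_+=(1,\sigma_+,0).
$$

Let $X_w(s)$ be the vector $X$ associated with $w$ in place of $Q$. It solves $DX=\mathsf MX+\mathsf N(X)$ in the plane $j=0$, and it tends to $0$ by (\ref{slow}). In this plane the origin is a stable focus, so $X_w$ decays like a power of $s$. Moreover, $Y=s^{a/2}X_w\not\equiv0$ solves $DY=(\mathsf M+\frac a2)Y+O(|X_w||Y|)$, whose linear part is conjugate to a rotation. Hence $|Y|$ is bounded above and below as $s\to\infty$, and variation of constants gives $A_0\in\C\setminus\{0\}$ such that
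\begin{equation}\label{spiral}
X_w(s)=\re\big(A_0s^{\sigma_+}e_+\big)+O(s^{-a})\quad\mbox{as }s\to\infty .
\end{equation}

Let $X^{\rm in}(s;\lambda,\omega)$ be the vector associated with the regular radial solution of (\ref{profile}) with $Q(0)=\lambda^{-m/2}$. It depends continuously on $(\lambda,\omega)$.

\begin{lemma}\label{inner}
Fix $s_1>0$ and $\Lambda>0$. If $\lambda$ is small and $|\omega|\leq\Lambda\lambda^{a/2}$, then $Q$ exists and has no zero for $0\leq s\leq s_1$. Moreover,
$$
X^{\rm in}(s;\lambda,\omega)=\lambda^{a/2}\re\big(A_0\lambda^{-i\nu}X_+(s)\big)+\omega X_0(s)+o(\lambda^{a/2})\quad\mbox{as }\lambda\to0,
$$
uniformly in $\omega$ and for $s$ in compact subsets of $(0,s_1]$.
\end{lemma}

\begin{proof}
Let $\hat X$ be the sum of the first two terms on the right. It solves (\ref{lin}), and $|\hat X|\leq C(\lambda/s)^{a/2}$ on $(0,s_1]$. The matrix $e^{\tau(\mathsf M+a/2)}$ is bounded for $\tau\geq0$. By Gronwall's inequality, the propagator of the homogeneous part of (\ref{lin}) therefore satisfies
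$$
|\Gamma(s,s')|\leq C(s'/s)^{a/2}\quad\mbox{for }0<s'\leq s\leq s_1 .
$$

Fix a large $R$. By (\ref{scaled}) and continuous dependence, $\tilde Q\to w$ in $C^1$ on bounded sets as $\lambda\to0$. So $Q$ has no zero for $s\leq R\lambda$, and $X^{\rm in}(R\lambda)\to X_w(R)$. On the other hand, $\hat X(R\lambda)\to\re(A_0R^{\sigma_+}e_+)$. By (\ref{spiral}), for small $\lambda$ we have
$$
|X^{\rm in}(R\lambda)-\hat X(R\lambda)|\leq CR^{-a},
$$
with $C$ independent of $R$. As long as $|X^{\rm in}-\hat X|\leq(\lambda/s)^{a/2}$ on $[R\lambda,s]$, Duhamel's formula gives
$$
|X^{\rm in}-\hat X|(s)\leq C\Big(\frac{R\lambda}s\Big)^{\frac a2}R^{-a}
+C\int_{R\lambda}^s\Big(\frac{s'}s\Big)^{\frac a2}\Big(\frac\lambda{s'}\Big)^{a}\frac{ds'}{s'}
\leq CR^{-\frac a2}\Big(\frac\lambda s\Big)^{\frac a2}.
$$
For large $R$ this improves the assumed bound, so it holds up to $s_1$. In particular, $f=\log|v|$ stays finite. Since $R$ is arbitrary, the lemma follows.
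\end{proof}

Next we construct the solutions near infinity.

\begin{lemma}\label{outer}
There is $S\geq1$ such that, for all small $(c,\omega)\in\R^2$, system (\ref{sys}) has a real solution $X^{\rm out}(s;c,\omega)=(f,Df,j)$ on $(S,\infty)$ with the following properties.
\begin{itemize}
\item[{\rm (1).}] It extends holomorphically to $\Pi=\{\re s>S\}$, where
$$
f=c+O(|s|^{-1}),\qquad Df+ij=-i\omega+O(|s|^{-1}).
$$
\item[{\rm (2).}] Uniformly in $\Pi$, we have $X^{\rm out}=cY_1+\omega Y_0+O(c^2+\omega^2)$. Here $Y_1\not\equiv0$ and $Y_0$ are bounded and holomorphic in $\Pi$, are real on $(S,\infty)$, and solve (\ref{lin}) with $\omega=0$ and $\omega=1$ respectively.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varphi=Df+ij+i\omega$. On the real axis, (\ref{fj}) is equivalent to $Df=\re\varphi$ together with
$$
\varphi'+i\varphi=\frac Hs,\qquad H=-(\varphi-i\omega)^2-a(\varphi-i\omega)-b(e^{(p-1)f}-1).
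$$
Let $\mathcal B$ be the space of holomorphic functions in $\Pi$ with $\|\varphi\|=\sup|s\varphi|<\infty$, regarded as a real Banach space. For $\varphi\in\mathcal B$ we define
$$
f(s)=c-\int_0^\infty\frac{(\varphi+\varphi^*)(s+\tau)}{2(s+\tau)}\,d\tau .
$$
Then $Df=\frac12(\varphi+\varphi^*)$. Since $|s+\tau|^2\geq|s|^2+\tau^2$, we also have $|f-c|\leq\frac{\pi}{2}\|\varphi\|/|s|$. The operator
$$
\mathcal Th(s)=-i\int_0^\infty e^{-\tau}h(s+i\tau)\,d\tau
$$
satisfies $(\mathcal Th)'+i\mathcal Th=h$. Because $|s|\leq(1+\tau)|s+i\tau|$ in $\Pi$, its norm on $\mathcal B$ is at most $2$.

It remains to solve $\varphi=\mathcal T(H/s)$. The right side is a smooth map of $(\varphi,c,\omega)\in\mathcal B\times\R^2$ into $\mathcal B$, and it vanishes at the origin. Its derivative in $\varphi$ at the origin has norm at most $C/S$. For large $S$, the implicit function theorem gives a smooth family $\varphi(\cdot\,;c,\omega)$ with $\varphi(\cdot\,;0,0)=0$. Setting $j=-\omega+\frac1{2i}(\varphi-\varphi^*)$, we obtain (1). Differentiating at $(c,\omega)=(0,0)$ gives (2). The first component of $Y_1$ tends to $1$ at infinity, so $Y_1\not\equiv0$.
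\end{proof}

The following lemma yields the transversality of the two families.

\begin{lemma}\label{trans}
The function $X_0$ is unbounded in $\Pi$. The same holds for $\alpha X_++\bar\alpha X_-$ for every $\alpha\in\C\setminus\{0\}$.
\end{lemma}

\begin{proof}
For $|\im s|\geq1$, equation (\ref{lin}) reads $X'=(\mathsf M/s+\mathsf J)X+\omega e_2$ and has bounded coefficients. Apply Gronwall's inequality on horizontal segments of length $2S$. It shows that a solution which is bounded in $\Pi$ is also bounded at the points $s=\pm i\tau$, $\tau\geq1$.

For $X_0$, the recursion (\ref{rec}) gives $(-1)^kf_k>0$. Hence $|f(i\tau)|=\sum|f_k|\tau^{2k+1}$ is unbounded, which proves the first claim.

The first component of $X_\pm$ is $s^{\sigma_\pm}F_\pm(s)$, where $F_\pm$ is even and entire. By (\ref{rec}), $F_\pm$ is of exponential type and is not a polynomial. Suppose that $\alpha X_++\bar\alpha X_-$ is bounded in $\Pi$. Then, for both signs and all $\tau\geq1$,
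$$
e^{\pm i\pi\sigma_+/2}\,\alpha\tau^{\sigma_+}F_+(i\tau)+e^{\pm i\pi\sigma_-/2}\,\bar\alpha\tau^{\sigma_-}F_-(i\tau)=O(1).
$$
The determinant of this $2\times2$ system is $2i\sin(i\pi\nu)\neq0$. So $F_+$ has polynomial growth on the imaginary axis.

Since $\mathsf J$ is real and antisymmetric, $\frac d{ds}|X_+|^2\leq\frac Cs|X_+|^2$ for $s>0$. So $F_+$ also has polynomial growth on the real axis. By the Phragm\'en--Lindel\"of principle in the four quadrants and Liouville's theorem, $F_+$ is a polynomial. This is a contradiction.
\end{proof}

We now complete the proof of Theorem \ref{T1}. The real solutions of (\ref{lin}) with $\omega=0$ form a three-dimensional space, which we identify with $\R^3$ by evaluation at $s_1=2S$. It contains the subspaces
$$
\mathcal P=\{\re(\alpha X_+):\alpha\in\C\},\qquad \mathcal Q=\mbox{Span}\{Y_1,\ Y_0-X_0\}.
$$
Clearly $\dim\mathcal P=2$. The functions $Y_1$ and $Y_0$ are bounded in $\Pi$, so Lemma \ref{trans} shows that $\dim\mathcal Q=2$ and $Y_1\notin\mathcal P$. Hence $\mathcal P\cap\mathcal Q$ is a line that does not contain $Y_1$. Consequently the map
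$$
\mathcal G(\vartheta,\hat c,\hat\omega)=\re\big(A_0e^{i\vartheta}X_+\big)-\hat c\,Y_1-\hat\omega\,(Y_0-X_0)\in\R^3
$$
has a zero $(\vartheta_0,\hat c_0,\hat\omega_0)$ with $\hat\omega_0\neq0$. This zero is nondegenerate. Indeed, the derivatives in $\hat c$ and $\hat\omega$ span $\mathcal Q$, while $\partial_\vartheta\mathcal G=\re(iA_0e^{i\vartheta_0}X_+)$ lies in $\mathcal P$ but not on the line $\mathcal P\cap\mathcal Q$.

For large integers $k$, we set
$$
\lambda=e^{-(\vartheta+k\pi)/\nu},\qquad (c,\omega)=(-1)^k\lambda^{a/2}(\hat c,\hat\omega),
$$
and
$$
\mathcal G_k(\vartheta,\hat c,\hat\omega)=(-1)^k\lambda^{-a/2}\big[X^{\rm in}(s_1;\lambda,\omega)-X^{\rm out}(s_1;c,\omega)\big].
$$
Note that $\lambda^{-i\nu}=(-1)^ke^{i\vartheta}$. By Lemmas \ref{inner} and \ref{outer}, the continuous maps $\mathcal G_k$ converge to $\mathcal G$ uniformly on compact sets. The degree of $\mathcal G$ on small balls around $(\vartheta_0,\hat c_0,\hat\omega_0)$ is $\pm1$. Therefore $\mathcal G_k$ has a zero for every large $k$, and these zeros can be chosen to converge to $(\vartheta_0,\hat c_0,\hat\omega_0)$.

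At such a zero, $X^{\rm in}$ and $X^{\rm out}$ are the same solution of (\ref{sys}). The corresponding $Q_k$ is thus global and has no zero, and so it is smooth by elliptic regularity. Since $sq'/q=-\frac m2+Df+ij$, Lemma \ref{outer}(1) gives (\ref{adm}). Assertion (1) of the theorem follows from the choice of $\lambda$ and $\omega$, assertion (2) from (\ref{scaled}), and assertion (3) from Lemmas \ref{inner} and \ref{outer}. \qed

\section{Proof of Theorem \ref{T2}}

In this section we build an approximate solution whose error vanishes to high order at $t=0$, and then correct it by a fixed point argument. We write
$$
F(u)=|u|^{p-1}u,\qquad \mathcal E(u)=iu_t+\Delta u+F(u).
$$

Choose a smooth function $0\leq A_1\leq1$ on $\R^{N-n}$ which vanishes exactly on $E$ and equals $1$ outside a compact set. Put $A=e^{1-1/A_1}$, with $A=0$ on $E$. Then
\begin{equation}\label{flat}
|\partial^\beta A|\leq C_{\beta,\epsilon}A^{1-\epsilon}\quad\mbox{for all }\beta\mbox{ and all }\epsilon\in(0,1).
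\end{equation}
If $n=N$, we take $A=0$. For $-1<t<0$ we define
$$
\theta=|t|+A(z),\qquad s=\frac{|y|^2}{4\theta},\qquad U_0=\theta^{-\frac m2-i\omega}q(s),\qquad V=|U_0|^{p-1}.
$$
Since $i\partial_tU_0+\Delta_yU_0+VU_0=0$, we have
\begin{equation}\label{exp}
U_0^{-1}\mathcal E\big(U_0(1+\eta)\big)=\mathcal L\eta+\mathcal M(1+\eta)+V\mathcal N(\eta),
\end{equation}
where
$$
\mathcal L\eta=i\eta_t+\Delta_y\eta+2\frac{\nabla_yU_0}{U_0}\cdot\nabla_y\eta+(p-1)V\re\eta,
$$
$$
\mathcal Mg=U_0^{-1}\Delta_z(U_0g),\qquad
\mathcal N(\eta)=(|1+\eta|^{p-1}-1)(1+\eta)-(p-1)\re\eta .
$$
The operator $\mathcal L$ is real-linear and commutes with multiplication by real functions of $z$. We may regard it as acting on functions of $(\theta,y)$, with $\partial_t=-\partial_\theta$.

For $\mu\in\R$, let $\mathcal S^\mu$ be the set of $\phi\in C^\infty([0,\infty);\C)$ which extend holomorphically, with $|\phi|\leq C|s|^\mu$, to some sector
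$$
\Omega=\{|\arg(s-S)|<\delta\},\qquad S\geq1,\quad 0<\delta\leq\pi/4 .
$$
The sector may depend on $\phi$. If $\phi\in\mathcal S^\mu$, then $\bar\phi\in\mathcal S^\mu$, and $\phi'\in\mathcal S^{\mu-1}$ by Cauchy's estimates in a smaller sector. Also $\mathcal S^\mu\mathcal S^{\mu'}\subset\mathcal S^{\mu+\mu'}$. By (\ref{adm}),
\begin{equation}\label{symb}
\frac{sq'}q+\frac m2+i\omega\in\mathcal S^{-1},\qquad |q|^{p-1}\in\mathcal S^{-1}.
\end{equation}

We begin with the linear problem. No nondegeneracy of $Q$ is needed, because possible resonances only produce logarithms.

\begin{lemma}\label{linear}
Let $\gamma_0<\mu$ be real numbers, $k\geq0$ an integer, and $h\in\mathcal S^\mu$. Then there are finitely many $\phi_\iota\in\mathcal S^\mu$, $\iota=0,1,\dots$, such that
$$
\mathcal L\Big(\sum_\iota\theta^{\gamma_0}(\log\theta)^\iota\phi_\iota(s)\Big)=\theta^{\gamma_0-1}(\log\theta)^kh(s).
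$$
\end{lemma}

\begin{proof}
Let $\mathbb L$ be the complex-linear operator on $\C^2$-valued functions determined by $\mathbb L(\eta,\bar\eta)=(\mathcal L\eta,\overline{\mathcal L\eta})$. For $\gamma\in\C$ we have $\mathbb L(\theta^\gamma\Phi(s))=\theta^{\gamma-1}\mathbb L_\gamma\Phi$, where
$$
\mathbb L_\gamma\Phi=s\Phi''+(\mathsf B+is\mathsf K)\Phi'+(\mathsf C-i\gamma\mathsf K)\Phi,\qquad \mathsf K=\mbox{diag}(1,-1),
$$
$$
\mathsf B=\mbox{diag}\Big(\frac n2+\frac{2sq'}q,\ \frac n2+\frac{2s\bar q'}{\bar q}\Big),\qquad
\mathsf C=\frac{p-1}2|q|^{p-1}\begin{pmatrix}1&1\\1&1\end{pmatrix}.
$$
By (\ref{symb}), the entries of $\mathsf B$ and $s\mathsf C$ lie in $\mathcal S^0$. We study $\mathbb L_\gamma\Phi=H:=(h,\bar h)$ for $\gamma$ in an open disc $\mathcal D$ whose closure lies in $\{\re\gamma<\mu\}$. We choose $\mathcal D$ to contain $\gamma_0$ and a real number $\gamma_1$ with
\begin{equation}\label{g1}
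\gamma_1<\frac m2-\frac n4-(p-1)\sup|q|^{p-1}.
\end{equation}

{\bf Step 1. Solutions near infinity}

Fix a sector $\Omega$ in which $H$, $\mathsf B$ and $\mathsf C$ are holomorphic and satisfy their bounds. We are free to increase $S$. With $\Phi=s^\gamma\Phi_0$ and $\Psi=\Phi_0'$, the equation becomes
\begin{equation}\label{Psi}
\Psi'+i\mathsf K\Psi=s^{-1-\gamma}H-\frac{\mathsf B+2\gamma}s\,\Psi-\frac{s\mathsf C+\gamma\mathsf B+\gamma(\gamma-1)}{s^2}\,\Phi_0 .
\end{equation}
A right inverse of $\frac d{ds}\pm i$ is given by
$$
g\mapsto-\int_0^\infty\exp\big(\pm i\tau e^{\pm i\delta}\big)\,g\big(s+\tau e^{\pm i\delta}\big)\,e^{\pm i\delta}\,d\tau .
$$
The exponential has modulus $e^{-\tau\sin\delta}$, and $|s|\leq|s+\tau e^{\pm i\delta}|\leq(1+\tau)|s|$ in $\Omega$. So this inverse is bounded for the norm $\sup_\Omega|s|^{-\beta}|g|$, uniformly in $S$ and for $\beta$ in bounded sets.

We apply it to (\ref{Psi}) in two ways. For the homogeneous equation we put $\Phi_0=\mathsf e-\int_s^\infty\Psi$ with $\mathsf e\in\C^2$, and take $\beta=-2$. For a particular solution we put $\Phi_0=\int_S^s\Psi$, and take $\beta=\mu-\re\gamma-1>-1$. In both cases the terms on the right of (\ref{Psi}) that are linear in $\Psi$ have norm $O(1/S)$, uniformly in $\gamma\in\mathcal D$. For large $S$ the Neumann series converges. We obtain homogeneous solutions $s^\gamma(\mathsf e+O(|s|^{-1}))$ and a particular solution that is $O(|s|^\mu)$ in $\Omega$. All of them are holomorphic in $\gamma\in\mathcal D$.

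{\bf Step 2. Matching}

Near $s=0$ the equation is the radial form of a system $\Delta\Phi+\cdots$ in $\R^n$ with smooth coefficients. For each value of $\Phi(0)\in\C^2$, the usual Volterra equation gives a unique smooth solution on $[0,\infty)$, which is entire in $\gamma$. Matching $(\Phi,\Phi')$ at $s=2S$ with the solutions of Step 1 is a $4\times4$ linear system for $(\Phi(0),\mathsf e)$. Its determinant $W(\gamma)$ is holomorphic in $\mathcal D$.

We claim that $W(\gamma_1)\neq0$. Otherwise $\mathbb L_{\gamma_1}$ has a nonzero kernel element with entries in $\mathcal S^{\gamma_1}$. The kernel is invariant under $(\Phi_1,\Phi_2)\mapsto(\bar\Phi_2,\bar\Phi_1)$, so we may take this element of the form $(\phi,\bar\phi)$. Then $g=U_0\theta^{\gamma_1}\phi(s)$, as a function of $(\theta,y)$, solves
$$
-ig_\theta+\Delta_yg+Vg+(p-1)VU_0\re(g/U_0)=0 .
$$
By (\ref{g1}), $g$ and its derivatives are in $L^2(\R^n)$. Multiplying by $\bar g$ and integrating the imaginary part, we get
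$$
\big|\theta\,\partial_\theta\log\|g\|_2\big|\leq(p-1)\sup|q|^{p-1}.
$$
But $\|g\|_2$ is a constant multiple of $\theta^{\gamma_1-m/2+n/4}$. This contradicts (\ref{g1}) and proves the claim.

By Cramer's rule, $\mathbb L_\gamma\Phi_\gamma=H$ has a solution $\Phi_\gamma$ that is meromorphic in $\mathcal D$, with poles only at the zeros of $W$. On a small circle around $\gamma_0$, it is $O(|s|^\mu)$ in $\Omega$ uniformly in $\gamma$. Set
$$
(\eta_1,\eta_2)=\frac{k!}{2\pi i}\oint\frac{\theta^\gamma\,\Phi_\gamma(s)}{(\gamma-\gamma_0)^{k+1}}\,d\gamma ,
$$
where the integral is over that circle. Then $\mathbb L(\eta_1,\eta_2)=\theta^{\gamma_0-1}(\log\theta)^kH$. By the residue theorem, $(\eta_1,\eta_2)$ is $\theta^{\gamma_0}$ times a polynomial in $\log\theta$. Its coefficients are multiples of Laurent coefficients of $\Phi_\gamma$, so their entries are in $\mathcal S^\mu$. The function $\frac12(\eta_1+\bar\eta_2)$ is the required solution.
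\end{proof}

We now introduce the weights
$$
d=\min\{1,\ \theta+|y|^2\},\qquad G=d^{-m/2}\langle x\rangle^{-N},\qquad \ell=d^{1/2}\langle x\rangle .
$$
The function $d$ is nondecreasing in $|t|$, and $d\geq|t|$. The region $\{d<1\}$ is bounded. Since $N(p-1)>2$, we have $G^{p-1}\leq\ell^{-2}$. We write $g=O_*(B)$ if $|\partial_x^\alpha g|\leq C_\alpha B\ell^{-|\alpha|}$ for all $\alpha$, or for all $\alpha$ up to a stated order.

\begin{lemma}\label{approx}
Let $K,J\geq1$ be integers. There are $T>0$ and a function $U$ on $[-T,0)\times\R^N$ such that $|U|\sim G$ and, for $|\alpha|\leq K$,
\begin{equation}\label{Ubounds}
|\partial_x^\alpha U|\leq CG|t|^{-|\alpha|/2},\qquad |\partial_x^\alpha\mathcal E(U)|\leq C|t|^{J-1}\langle x\rangle^{-N-2J}.
\end{equation}
Moreover, $U=U_0(1+O(d^{3/4}))$ where $d$ is sufficiently small.
\end{lemma}

\begin{proof}
Fix an integer $M\geq m+J+K$.

{\bf Step 1. An error that is flat at the blow-up set}

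For an integer $l\geq0$, let $\mathcal C_l$ be the set of finite sums of terms
$$
\mathsf a(z)\,\theta^{l-k}(\log\theta)^\iota\,\phi(s),\qquad k\geq1,\quad \iota\geq0,\quad \phi\in\mathcal S^{l-1/2},
$$
where $\mathsf a$ is a product of exactly $k$ partial derivatives of $A$, each of positive order. If $n=N$, then $\mathcal C_l=\{0\}$. These classes have the following properties.
\begin{itemize}
\item[(a)] $\mathcal C_l$ is stable under conjugation and under $\partial_z$, because $\partial_z\theta=\partial_zA$ and $\partial_zs=-s\,\partial_zA/\theta$.
\item[(b)] $\mathcal C_l\mathcal C_{l'}\subset\mathcal C_{l+l'}$. Also $V\mathcal C_l\subset\mathcal C_{l-1}$ for $l\geq1$, by (\ref{symb}).
\item[(c)] $\partial_zU_0/U_0=-\partial_zA\,\theta^{-1}(\frac m2+i\omega+sq'/q)\in\mathcal C_0$, by (\ref{symb}). Hence $\mathcal M1\in\mathcal C_0$ and $\mathcal M\mathcal C_l\subset\mathcal C_l$.
\item[(d)] For $l\geq1$ and $g\in\mathcal C_{l-1}$, there is $\eta\in\mathcal C_l$ with $\mathcal L\eta=g$. This is Lemma \ref{linear} with $\gamma_0=l-k$ and $\mu=l-\frac12$.
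\item[(e)] Every $g\in\mathcal C_l$ is $O_*(d^{l-1/4})$ in $\{d<1\}$.
\end{itemize}
To check (e), note that $|\mathsf a|\leq C_\epsilon\theta^{k-\epsilon}$ by (\ref{flat}), and that $1+s\sim d/\theta$. So each term is bounded by
$$
C\theta^{l-\epsilon}(1+|\log\theta|)^\iota(d/\theta)^{l-1/2}\leq C\theta^{1/4}d^{l-1/2}\leq Cd^{l-1/4}.
$$
A derivative in $y$ costs a factor $d^{-1/2}$, and a derivative in $z$ costs nothing by (a). In the same way, (\ref{symb}) and (c) give $|U_0|\sim G$, $U_0=O_*(G)$ and $V=O_*(d^{-1})$ in $\{d<1\}$.

We look for $\eta=\eta_1+\dots+\eta_M$ with $\eta_l\in\mathcal C_l$. Give $\eta_l$ and $\bar\eta_l$ the weight $l$, and let $\mathcal N_l$ be the part of weight $l$ in the Taylor series of $\mathcal N(\eta)$. Since $\mathcal N$ vanishes to second order at $0$, the term $\mathcal N_l$ depends only on $\eta_1,\dots,\eta_{l-1}$, and it lies in $\mathcal C_l$. With $\eta_0=1$, properties (b)--(d) allow us to solve successively
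$$
\mathcal L\eta_l=-\mathcal M\eta_{l-1}-V\mathcal N_l,\qquad l=1,\dots,M .
$$
By (e), $\eta=O_*(d^{3/4})$. So $|\eta|\leq\frac12$ in $\{d\leq d_0\}$ for some $d_0\in(0,1)$.

Expand $\mathcal N$ to degree $2M$. Both the terms of weight larger than $M$ and the Taylor remainder are $O_*(d^{M+3/4})$. By (\ref{exp}), the function $\tilde U=U_0(1+\eta)$ therefore satisfies
\begin{equation}\label{flaterr}
\mathcal E(\tilde U)=U_0\Big[\mathcal M\eta_M+V\Big(\mathcal N(\eta)-\sum_{l\leq M}\mathcal N_l\Big)\Big]=O_*(Gd^{M-1/4})\quad\mbox{in }\{d\leq d_0\}.
\end{equation}

{\bf Step 2. Localization}

Let $\chi\in C_c^\infty(\R^N;[0,1])$ equal $1$ near $\{0\}\times E$ and be supported in $\{A(z)+|y|^2<d_0/2\}$. For $|t|<d_0/2$, we set
$$
U_1=\exp\big(\chi\log\tilde U-N(1-\chi)\log\langle x\rangle\big),
$$
where $\log\tilde U=-(\frac m2+i\omega)\log\theta+\log q(s)+\log(1+\eta)$ with continuous branches.

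On the closure of $\{0<\chi<1\}$, the function $d$ is bounded below. There $\log\tilde U$ and all its $x$-derivatives are bounded, by (\ref{adm}) and Step 1. The same holds for $\partial_t\tilde U$, by (\ref{flaterr}). Where $\chi=0$ we have $U_1=\langle x\rangle^{-N}$. Thus, in all of $\R^N$,
$$
|U_1|\sim G,\qquad U_1=O_*(G),\qquad \mathcal E(U_1)=O_*(G\ell^{-2}d^M).
$$

{\bf Step 3. An error that is flat in time}

For $1\leq k<J$, we define
$$
U_{k+1}=U_k+g_k,\qquad g_k(t)=-i\int_t^0\mathcal E(U_k)(t')\,dt' .
$$
Then
\begin{equation}\label{iter}
\mathcal E(U_{k+1})=\Delta g_k+F(U_k+g_k)-F(U_k).
\end{equation}
We claim that, for small $T$ and $1\leq k\leq J$, we have $|U_k|\sim G$ and
\begin{equation}\label{ind}
U_k=O_*(G),\qquad \mathcal E(U_k)=O_*\big(G\ell^{-2k}|t|^{k-1}d^M\big)\quad\mbox{up to order }K+2(J-k).
\end{equation}
This holds for $k=1$. Assume it for some $k<J$. In the bound for $\partial^\alpha\mathcal E(U_k)$, the total power of $d$ is $M-\frac m2-k-\frac{|\alpha|}2\geq0$. So this bound is nondecreasing in $|t|$, and integration gives
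$$
g_k=O_*(G\ell^{-2k}|t|^kd^M)\quad\mbox{up to order }K+2(J-k).
$$
In particular $g_k=O_*(|t|G)$. Hence, for small $T$, we have $|U_k+\tau g_k|\sim G$ for $0\leq\tau\leq1$. The real differential of $F$ then satisfies $F'(U_k+\tau g_k)=O_*(G^{p-1})$. Since $G^{p-1}\leq\ell^{-2}$, identity (\ref{iter}) gives (\ref{ind}) for $k+1$.

The function $U=U_J$ satisfies (\ref{Ubounds}), because $\ell\geq|t|^{1/2}$. The last assertion follows from $\eta=O(d^{3/4})$ and $|g_k|\leq C|t|G\leq CdG$.
\end{proof}

Now we prove Theorem \ref{T2}. We look for a solution $u=U+\phi$, where $\phi$ is a fixed point of
\begin{equation}\label{duh}
\mathcal A(\phi)(t)=-i\int_t^0e^{i(t-t')\Delta}\big[F(U+\phi)-F(U)+\mathcal E(U)\big](t')\,dt' .
\end{equation}
For $-1<t<0$ we use the norms
$$
\|\phi\|_t=\sum_{|\alpha|+|\beta|\leq K}|t|^{|\alpha|}\|x^\beta\partial^\alpha\phi\|_2 .
$$
They all define the same Banach space $\mathcal H$. The identity $xe^{i\tau\Delta}=e^{i\tau\Delta}(x-2i\tau\nabla)$ gives
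\begin{equation}\label{prop}
\|e^{i(t-t')\Delta}\phi\|_t\leq C_1\|\phi\|_t\leq C_1|t/t'|^K\|\phi\|_{t'}\quad\mbox{for }t\leq t'<0,
\end{equation}
where $C_1$ depends only on $K$ and $N$. Since $K\geq4N$, the Sobolev embedding gives
\begin{equation}\label{sob}
|\partial^\alpha\phi|\leq C|t|^{-K}\langle x\rangle^{-N}\|\phi\|_t\leq C|t|^{-K}G\,\|\phi\|_t\quad\mbox{for }|\alpha|\leq K/2 .
\end{equation}

The order of the following choices matters. Put $C_0=2p\sup|Q|^{p-1}$, and fix an integer $P\geq K+1$ with $P-K\geq2C_1(C_0+1)$. Then take $U$ from Lemma \ref{approx} with $J=P+1$. Finally, $T$ will be taken small. By (\ref{Ubounds}), $\|\mathcal E(U)\|_t\leq C|t|^P$. We work in the complete metric space
$$
\Sigma=\Big\{\phi\in C([-T,0);\mathcal H)\ \Big|\ \|\phi\|_*:=\sup_t|t|^{-P}\|\phi(t)\|_t\leq1\Big\}.
$$

Let $\phi\in\Sigma$. By (\ref{sob}), $|\partial^\alpha\phi|\leq C|t|G$ for $|\alpha|\leq K/2$. So $|U+\phi|\sim G$ for small $T$. Where $d$ is small, $U+\phi=U_0(1+O(d^{3/4}))$ and $V\leq\sup|Q|^{p-1}/|t|$. Elsewhere $U+\phi$ is bounded. Hence, for small $T$ and $1\leq k\leq K$,
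\begin{equation}\label{Fbounds}
|F'(U+\phi)|=p|U+\phi|^{p-1}\leq\frac{C_0}{|t|},\qquad |F^{(1+k)}(U+\phi)|\leq\frac{C}{|t|}G^{-k}.
\end{equation}

We claim that, for small $T$ and all $g\in\mathcal H$,
\begin{equation}\label{mult}
\|F'(U+\phi)g\|_t\leq\frac{C_0+1}{|t|}\|g\|_t .
\end{equation}
The derivative $\partial^\alpha[F'(U+\phi)g]$ is the sum of $F'(U+\phi)\partial^\alpha g$ and of terms
$$
F^{(1+k)}(U+\phi)\big[\partial^{\alpha_1}v_1,\dots,\partial^{\alpha_k}v_k,\ \partial^{\alpha_0}g\big].
$$
Here $k\geq1$, each $v_\iota$ is $U$ or $\phi$, the multi-indices $\alpha_1,\dots,\alpha_k$ are nonzero, and $\alpha_0+\dots+\alpha_k=\alpha$. We estimate their contributions to $\|\cdot\|_t$.
\begin{itemize}
\item By (\ref{Fbounds}), the terms $F'(U+\phi)\partial^\alpha g$ contribute at most $C_0|t|^{-1}\|g\|_t$ in total.
\item Suppose that no factor $\phi$ carries more than $K/2$ derivatives. By (\ref{Ubounds}) and (\ref{Fbounds}), the term is at most $C|t|^{-1-(|\alpha|-|\alpha_0|)/2}|\partial^{\alpha_0}g|$. Since $|\alpha|>|\alpha_0|$, it contributes at most $C|t|^{-1/2}\|g\|_t$.
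\item Otherwise exactly one factor $\phi$ carries more than $K/2$ derivatives, and $|\alpha_0|<K/2$. We estimate that factor, together with $x^\beta$, in $L^2$, and we apply (\ref{sob}) to $g$. The powers of $G$ cancel, and the contribution is at most $C|t|^{-1-K}\|\phi\|_t\|g\|_t\leq C\|g\|_t$.
\end{itemize}
This proves (\ref{mult}).

The set $\Sigma$ is convex. By (\ref{prop}), (\ref{mult}) and the mean value theorem, for $\phi_1,\phi_2\in\Sigma$ we obtain
$$
\|\mathcal A(\phi_1)-\mathcal A(\phi_2)\|_*\leq\frac{C_1(C_0+1)}{P-K}\|\phi_1-\phi_2\|_*\leq\frac12\|\phi_1-\phi_2\|_* .
$$
Also $\|\mathcal A(0)\|_*\leq CT\leq\frac12$ for small $T$. Thus $\mathcal A$ is a contraction of $\Sigma$ into itself, and it has a fixed point $\phi$.

The function $u=U+\phi$ solves (\ref{NLS}) and belongs to $C([-T,0);H^K)$. It satisfies
$$
|u|\sim d^{-m/2}\langle x\rangle^{-N}\ \mbox{ everywhere},\qquad u=U_0\big(1+O(d^{3/4})\big)\ \mbox{ where $d$ is small}.
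$$
The first relation gives $|x|u(t)\in L^2$, because $N\geq3$. It also gives (1) and (2), because $\min_xd=|t|$ and $A(z)+|y|^2$ vanishes exactly on $\{0\}\times E$. If $z_0\in E$, then $A(z_0+\sqrt{|t|}\,\zeta)=o(|t|)$ locally uniformly in $\zeta$, since $A$ vanishes to infinite order at $z_0$. The second relation then gives (3). \qed

\section{Proof of Theorem \ref{T3}}

We have $\frac{2(p+1)}{p-1}=2+2m$, and the assumption $p>p_S(N)$ means that $N>2+2m$. Hence $3\leq n\leq N$ and $2+2m<n\leq3+2m$. The critical index in dimension $n$ therefore satisfies
$$
1<\frac n2-m\leq\frac32<2+\sqrt{n-1}.
$$
In other words, $p_S(n)<p<p_{JL}(n)$. By Theorem \ref{T1}, there are infinitely many admissible profiles in dimension $n$. Applying Theorem \ref{T2} to any one of them gives the required solution. Its mass and energy are finite, since $H^K\subset H^1\cap L^\infty$. Taking $E$ to be a point gives the last assertion. \qed

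\end{document}
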